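# Twistor deformations and the multiplicative decomposition theorem for Lagrangian fibrations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\pi:M\to B$ be a Kähler Lagrangian fibration over a manifold, possibly noncompact and with arbitrary singular fibres. We prove that $R\pi_*\mathbb Q$ has a decomposition into shifted perverse sheaves that is compatible with cup product. We show that the $k$-th perverse sheaf is the direct image of the sheaf of $k$-forms on a formal twistor deformation of $M$, once the deformation parameter is inverted. The same method proves the Fourier–Mukai conjecture of Maulik, Shen and Yin, and computes the algebraic Hodge cohomology of moduli spaces of connections.

## 1. Introduction

Let $(M,\sigma)$ be a holomorphic symplectic manifold of dimension $2n$. Let $\pi:M\to B$ be a proper surjective holomorphic map with connected fibres onto a connected complex manifold, whose smooth fibres are Lagrangian. Fix a closed real $(1,1)$-form $\omega$ that is positive on $\ker d\pi$. Such a form exists if $M$ is Kähler or $\pi$ is projective. Put
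$$K=R\pi_*\mathbb Q_M,\qquad P_kK={}^p\tau_{\le n+k}K,\qquad V_k={}^p\mathcal H^{n+k}K .$$
Let $(\mathcal V_k,F)$ be the filtered right $\mathcal D$-module underlying $V_k$, and $\widetilde{\mathcal V}_k$ its Rees module. Write $\Lambda=\mathbb C((\hbar))$.

### Previous results

*Forms and perverse sheaves.* Shen and Yin [SY1] proved that perverse numbers equal Hodge numbers for compact hyperkähler manifolds. Schnell [Sch] proved their sheaf-theoretic symmetry conjecture [SY2]. He related $V_k$ to $R\pi_*\Omega^k_M$ after passing to associated graded objects on both sides, and asked whether the two sides can be related without doing so. His theorem is a linearized form of a conjecture of Maulik, Shen and Yin [MSY1] on the Fourier–Mukai transform of $\Omega^k_M$. They proved that conjecture for smooth fibrations and for elliptic surfaces with nodal fibres over a nonproper curve.

*Cup product.* A decomposition $K=\bigoplus_k K_{(k)}$ with $K_{(k)}\cong V_k[-n-k]$ is *multiplicative* if cup product maps $K_{(i)}\otimes K_{(j)}$ into $K_{(i+j)}$.

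- Abelian schemes have such a decomposition [DM].
- On global cohomology, multiplicative splittings exist for compact hyperkähler manifolds [SY1], and for Hitchin systems through $P=W$ [MS, HMMS].
- On the sheaf level, the *filtration* $P$ is multiplicative for dualizable abelian fibrations with Fourier vanishing [MSY2], and for Ngô fibrations with rationally smooth total space [WWY].
- A multiplicative perverse filtration need not have a multiplicative splitting, even for compactified Jacobians of nodal curves [BMSY].

The recent paper [MD] conjectures that every Lagrangian fibration has a multiplicative decomposition. It approaches this through dual fibrations and deformation quantization. We claim no priority for special cases treated there.

### New results

We prove both conjectures and answer Schnell's question.

**Theorem A.** *The complex $K$ has a multiplicative decomposition in $D^b_c(B,\mathbb Q)$. Moreover, let $\Bbbk=\mathbb R$, or $\Bbbk=\mathbb Q$ if $[\omega]$ is rational. Then Deligne's decomposition of $K\otimes\Bbbk$ attached to $[\omega]$ is multiplicative. Its second summand contains a class $\vartheta\in[\omega]+\pi^*H^2(B,\Bbbk)$, and $\vartheta^{n+1}=0$.*

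In particular, the perverse filtration splits multiplicatively on the cohomology of $M$ and of every fibre. No dual fibration, section, group scheme or support theorem is used. We do not claim a lift to Chow motives.

A formal deformation $\mathcal M$ of $M$ over $\mathbb C[[\hbar]]$ has *twistor type* if its Kodaira–Spencer class has a representative in $A^{0,1}(T_M)$ with the same image in $A^{0,1}(\pi^*T_B)$ as $\sigma^{-1}\omega$. The twistor family of a hyperkähler metric is an example. The map $\pi$ does not extend holomorphically to $\mathcal M$, but we can still push sheaves forward along it. Forms on $\mathcal M$ are relative to $\mathbb C[[\hbar]]$.

**Theorem B.** *A deformation $\mathcal M$ of twistor type exists. For any such $\mathcal M$ and every $k$, the natural map*
$$P_kK\otimes\Lambda\longrightarrow \big(R\pi_*\Omega_{\mathcal M}^{\le k}\big)[\hbar^{-1}]$$
*is an isomorphism. Consequently*
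$$\big(R\pi_*\Omega^k_{\mathcal M}\big)[\hbar^{-1}]\;\cong\; V_k[-n]\otimes\Lambda .$$
*Before inverting $\hbar$, the complex $R\pi_*\Omega^k_{\mathcal M}[n]$ is the derived $\hbar$-adic completion of the de Rham complex of $\widetilde{\mathcal V}_k$.*

Setting $\hbar=0$ recovers Schnell's isomorphism $R\pi_*\Omega^k_M[n]\cong\operatorname{gr}^F\mathrm{DR}(\mathcal V_k)$.

For local coordinates $t_j$ on $B$, define vector fields $v_j$ by $\iota_{v_j}\sigma=dt_j$. Put $f_j=\iota_{v_j}\omega$, and let $y_j$ be the fibre coordinates on $T^*B$. The operator $\bar\partial-\sum y_jf_j$ defines a holomorphic line bundle $\mathcal L$ on $\widetilde M=M\times_BT^*B$. Let $\tilde\pi:\widetilde M\to T^*B$ be the projection.

**Theorem C.** *On a neighbourhood of the zero section of $T^*B$,*
$$R\tilde\pi_*(\Omega^k_M\otimes\mathcal L)[n]\cong\operatorname{gr}^F\mathcal V_k .$$
*Conjecture 0.1 of [MSY1] holds.*

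Finally, let $M_{\rm Dol}$ be the moduli space of stable Higgs bundles of coprime rank and degree on a smooth projective curve of genus at least two. Let $M_{\rm dR}$ be the corresponding moduli space of connections, with scalar residue at one point.

**Corollary D.** *The algebraic coherent cohomology of $M_{\rm dR}$ satisfies*
$$\dim H^q(M_{\rm dR},\Omega^p)=\dim\operatorname{gr}^P_pH^{p+q}(M_{\rm Dol},\mathbb Q).$$

In rank one this is the known computation for the universal vector extension of the Jacobian; see [La].

### Method

We construct two multiplicative filtrations on models of $K$. The Hodge filtration of $\mathcal M$ is opposite to $P$ (§§3 and 5). A truncation of a Weil algebra built from the $v_j$ represents $P$ (§6). Their homotopy intersection gives the decomposition (§7).

The operators in §3 and their $\mathfrak{sl}_3$ relation come from [Sch], although we do not use its main theorems. Describing a deformation by a closed 2-form of constant rank is a standard device; see [BDV]. The construction in §6 adapts the BRST model of equivariant cohomology [Ka].

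## 2. The Rees model

Let $\mathcal A=\pi_*\mathcal A_M^{\bullet,\bullet}$ be the direct image of the algebra of smooth forms. Its differential is $\bar\partial$ unless stated otherwise. Put $F^k\mathcal A=\bigoplus_{p\ge k}\mathcal A^{p,\bullet}$, and
$$\mathcal R=\mathcal A[\hbar],\qquad d_\hbar=\bar\partial+\hbar\partial .$$
Give $\hbar^m\mathcal A^{p,q}$ the *weight* $m-p$, and write $\mathcal R_m$ for the part of weight $m$. Multiplying $(p,q)$-forms by $\hbar^p$ identifies the de Rham algebra $(\mathcal A,d)$ with $\mathcal R_0$. Thus $\mathcal R_0$ represents $K\otimes\mathbb C$. The map $\hbar:\mathcal R_m\to\mathcal R_{m+1}$ is bijective for $m\ge0$. A bar over a complex denotes reduction modulo $\hbar$.

Let $\widetilde{\mathcal D}$ be the Rees ring of $\mathcal D_B$. It is locally generated by $\mathcal O_B$, $\hbar$ and the elements $y_j=\hbar\,\partial/\partial t_j$ of weight one. The filtered direct image of the canonical bundle of $M$ is computed, up to a shift, by
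$$\mathcal C=\mathcal A\otimes_{\mathcal O_B}\widetilde{\mathcal D},\qquad d_{\mathcal C}(\alpha\otimes u)=d_\hbar\alpha\otimes u+\sum_j dt_j\wedge\alpha\otimes y_ju .$$
Write $\operatorname{Sp}$ for the de Rham (Spencer) complex of a complex of right $\widetilde{\mathcal D}$-modules. Locally it adjoins odd variables $\xi_j$ of degree $-1$ and weight one, and adds the differential $\sum y_j\,\partial/\partial\xi_j$. The augmentation $\operatorname{Sp}(\mathcal C)\to\mathcal R$ is a quasi-isomorphism. Define
$$P_k\mathcal R=\operatorname{Sp}(\tau_{\le n+k}\mathcal C),\qquad P_k\mathcal A=\overline{P_k\mathcal R}.$$

We use two known results, as does [Sch]. Both are local on $B$, where $\omega$ becomes Kähler after adding an exact form from the base.

1. Every fibre of $\pi$ has pure dimension $n$, and $\sigma$ vanishes on a resolution of it [Ma]. In particular $V_k=0$ unless $0\le k\le 2n$.
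2. The filtered direct image is strict, so $\mathcal H^{n+k}\mathcal C=\widetilde{\mathcal V}_k$ has no $\hbar$-torsion. The $V_k$ underlie pure Hodge modules, and $\omega^j:\widetilde{\mathcal V}_{n-j}\to\widetilde{\mathcal V}_{n+j}$ is an isomorphism [Sa1, Sa2, Mo].

**Lemma 2.1.**

(a) *In the derived category of graded $\widetilde{\mathcal D}$-modules, $\mathcal C$ is the sum of its shifted cohomology modules. Every cocycle of $\overline{\mathcal C}$ lifts locally to a cocycle of $\mathcal C$. Hence $P_k\mathcal A=\operatorname{Sp}(\tau_{\le n+k}\overline{\mathcal C})$, and this is a direct summand of $\mathcal A$ in $D^b_{\rm coh}(B)$.*

(b) *For $m\ge0$, the map $(P_k\mathcal R)_m\to\mathcal R_m$ represents $P_kK\otimes\mathbb C\to K\otimes\mathbb C$.*

(c) *The form $\sigma$ acts by zero on the cohomology of $\mathcal C$ and of $\overline{\mathcal C}$. Also $[\sigma]\in P_1H^2(M,\mathbb C)$.*

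(d) *The map $P_0\mathcal R\to\mathcal R$ is isomorphic to $\pi^*:(\Omega_B^\bullet[\hbar],\hbar\partial)\to\mathcal R$.*

*Proof.* (a) The splitting follows from hard Lefschetz by Deligne's criterion [De]. If $d_{\mathcal C}x=\hbar x'$, then $x'$ is a cocycle whose class is torsion. So locally $x'=d_{\mathcal C}x''$, and $x-\hbar x''$ is a cocycle.

(b) By (a), multiplication by $\hbar$ is a quasi-isomorphism between consecutive nonnegative weights of $P_k\mathcal R$. The colimit is the specialization at $\hbar=1$. This is the perverse truncation, because the de Rham functor is $t$-exact.

(c) On a fibre $M_b$, the class of $\sigma$ lies in $F^2H^2(M_b)$. It also lies in $W_1$, since it vanishes on a resolution. These subspaces intersect trivially, so $\sigma$ is exact near $M_b$. It therefore acts by zero on $\mathcal V_k$, hence on $\widetilde{\mathcal V}_k$ and on its reduction. It follows that $\sigma$ carries $1\in P_0$ into $P_1$.

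(d) The sheaf $\mathcal H^jV_{2n}$ is a summand of $R^{3n+j}\pi_*\mathbb Q$, which vanishes for $j>-n$. So $V_0\cong V_{2n}$ has strict support $B$ and equals $\mathbb Q_B[n]$. The subcomplex $\Omega_B^\bullet\otimes\widetilde{\mathcal D}$ of $\mathcal C$ resolves the Rees module of $\Omega_B^n$, placed in degree $n$. It maps quasi-isomorphically to $\tau_{\le n}\mathcal C$, because the single jump of the Hodge filtration can be read off over the smooth locus. Now apply $\operatorname{Sp}$. ∎

## 3. An opposite filtration on the Dolbeault complex

Write $e_j=dt_j\wedge$ and $\iota_j=\iota_{v_j}$. The Lagrangian condition gives $v_j(t_l)=0$, so the Hamiltonian fields $v_j$ commute. The operators $\bar\partial$, $e_j$, $\iota_l$ all anticommute.

Let $E=\sigma\wedge$ and $L=\omega\wedge$. Pointwise linear algebra completes $E$ to an $\mathfrak{sl}_2$-triple $(E,\,p-n,\,Y)$ commuting with $\bar\partial$. Let $w=e^Ee^{-Y}e^E$ be its Weil element. It maps $\mathcal A^{p,q}$ to $\mathcal A^{2n-p,q}$. Since $[E,\iota_j]=-e_j$ and $[E,e_j]=0$, the operators $\iota_j,e_j$ span a standard representation. Thus
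$$[Y,e_j]=-\iota_j,\qquad w\iota_jw^{-1}=-e_j. \tag{1}$$

A *contraction* is a derivation of $\mathcal A_M^{\bullet,\bullet}$ of bidegree $(-1,1)$, that is, contraction with a $T_M$-valued $(0,1)$-form. A derivation that lowers $p$ by two or more vanishes. So contractions commute with each other and with the $\iota_j$.

The first identity in (1) holds for any $(1,0)$-form and its dual vector field. It shows that $N_\omega=[L,Y]$ is the contraction with $N_\omega\sigma=\omega$. Hence
$$N_\omega(dt_j)=\iota_j\omega=f_j,\qquad [L,[L,Y]]=-(N_\omega\omega)\wedge . \tag{2}$$
Call a contraction $N$ *admissible* if $[\bar\partial,N]=0$ and $N(dt_j)=f_j$ for all $j$.

Fix $b\in B$, and let $H$ be the total cohomology of the derived fibre $\mathcal A\otimes^{\mathbf L}_{\mathcal O_B}\mathbb C_b$. It is finite-dimensional and graded by holomorphic degree: $H=\bigoplus_p H^p$. By Lemma 2.1(a), the derived fibres of the $P_i\mathcal A$ give a filtration by graded subspaces $P_iH$.

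Suppose that an $\mathcal O_B$-linear operator of even degree $m$ commutes with $\bar\partial$ and all $e_j$. Then it acts on $\overline{\mathcal C}$, so it maps $P_iH$ into $P_{i+m}H$. Its action on $\operatorname{gr}^PH$ is induced by its action on the cohomology of $\overline{\mathcal C}$. We call such operators *linear*. For example, $L$ is linear and satisfies hard Lefschetz on $\operatorname{gr}^PH$.

**Lemma 3.1.** *We have $E\,P_iH\subset P_{i+1}H$ and $Y\,P_iH\subset P_{i-1}H$. Hence*
$$w(P_iH^p)=P_{i+n-p}H^{2n-p}. \tag{3}$$

*Proof.* The first inclusion follows from Lemma 2.1(c). For the second, work near $b$ with
$$\operatorname{Sp}(\overline{\mathcal C})=\Big(\mathcal A[y,\xi],\ \bar\partial+\sum y_je_j+\sum y_j\,\partial/\partial\xi_j\Big). \tag{4}$$
By (1), the operator $Y-\sum\xi_j\iota_j$ commutes with this differential. It lifts $Y$ under the augmentation $y,\xi\mapsto0$.

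The operator $Y$ has degree $-2$, so it maps $\tau_{\le m}\overline{\mathcal C}$ into $\tau_{\le m-1}\overline{\mathcal C}$. The same holds for $\iota_j$, which has degree $-1$ and anticommutes with the differential of $\overline{\mathcal C}$. This proves the second inclusion.

Both $E$ and $Y$ therefore preserve the filtration of $H$ by $2i-p$. So do $w$ and $w^{-1}$, which gives (3). ∎

**Proposition 3.2.** *If $N$ is admissible, then for every $k$ the composite*
$$u_k:\ P_k\mathcal A\longrightarrow\mathcal A\xrightarrow{\ e^{-N}\ }\mathcal A\longrightarrow\mathcal A/F^{k+1}$$
*is a quasi-isomorphism.*

*Proof.* Both complexes have bounded coherent cohomology. It suffices to show, for each $b$, that $e^{-N}:P_kH\to H/F^{k+1}H$ is bijective.

Put $G_{i,p}=\operatorname{gr}^P_iH^p$. On $G=\bigoplus G_{i,p}$, the operators $E,Y,L$ induce operators of bidegrees $(1,2)$, $(-1,-2)$, $(2,1)$. By (2), the operator $[L,[L,Y]]$ on $\mathcal A$ is linear of degree two, so it raises $P$ by at most two. The corresponding operator on $G$ raises $i$ by three, and hence vanishes.

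Hard Lefschetz completes $(L,\,i-n)$ to an $\mathfrak{sl}_2$-triple on $G$ that commutes with the grading $2p-i$. Its Weil element $w_L$ maps $G_{i,p}$ to $G_{2n-i,\,p+n-i}$. For this triple, $Y$ has weight $-1$ and is killed by $(\operatorname{ad}L)^2$. Thus $w_LYw_L^{-1}=[L,Y]$. Conjugating $(Y,\,n-p,\,E)$ by $w_L$ gives a triple
$$(X,\ i-p,\ X'),\qquad X=[L,Y],$$
which preserves the grading $i+p$.

Filter $H$ by $U_m=\sum_{i+p\le m}P_iH^p$. The operator $N-N_\omega$ is linear of degree zero and lowers $p$, so it maps $U_m$ into $U_{m-1}$. Hence $N$ preserves $U$, and it induces $X$ on
$$T=\operatorname{gr}^U_mH=\bigoplus_{i+p=m}G_{i,p}.$$
Grade $T$ by $i-p$, and put $c=2k-m$. On $\operatorname{gr}^U_m$, our map is
$$e^{-X}:T_{\le c}\longrightarrow T/T_{<-c}.$$
In $\mathrm{SL}_2$ we have $e^{-X}=e^{-X'}w'e^{-X'}$, where $w'=e^{X'}e^{-X}e^{X'}$ reverses weights. The operator $e^{-X'}$ preserves $T_{\le c}$ and $T_{<-c}$, and $w'T_{\le c}=T_{\ge-c}$. So the map is bijective. ∎

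The case $k=0$ is a form of Matsushita's theorem on $R\pi_*\mathcal O_M$.

**Corollary 3.3.** *The algebra map*
$$\rho_0:(A^\bullet(B),\bar\partial)\to(A^{0,\bullet}(M),\bar\partial),\qquad dt_j\mapsto-f_j,\quad d\bar t_j\mapsto d\bar t_j,$$
*is an injective quasi-isomorphism.*

*Proof.* By Lemma 2.1(d), the corresponding map of complexes of fine sheaves represents $u_0$. Where $\pi$ is submersive, the $f_j$ restrict to a basis of the $(0,1)$-forms on the fibre. So $\rho_0$ is pointwise injective on a dense open set. ∎

## 4. Proof of Theorem C

Consider the Koszul complex $\mathcal K=(\Omega_M^\bullet\otimes\mathcal O_{\widetilde M},\ \sum y_je_j)$ on $\widetilde M$. By flat base change,
$$R\tilde\pi_*\mathcal K=\overline{\mathcal C}\otimes_{\operatorname{Sym}T_B}\mathcal O_{T^*B}.$$
Its cohomology in degree $n+k$ is $\operatorname{gr}^F\mathcal V_k$. On the Dolbeault resolution of $\mathcal K$, equation (2) gives
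$$e^{-N_\omega}\Big(\bar\partial+\sum y_je_j\Big)e^{N_\omega}=\bar\partial-\sum y_jf_j+\sum y_je_j .$$
Thus $e^{-N_\omega}$ is an isomorphism $\mathcal K\cong\mathcal K\otimes\mathcal L$ in the derived category. Projecting to the terms of degree at most $k$, we obtain
$$\tau_{\le n+k}R\tilde\pi_*\mathcal K\longrightarrow R\tilde\pi_*(\mathcal K^{\le k}\otimes\mathcal L). \tag{5}$$
Both sides have bounded coherent cohomology. The derived restriction of (5) to the zero section is $u_k$. By Proposition 3.2 and Nakayama's lemma, (5) is an isomorphism near the zero section.

The map (5) for $k-1$ factors through the map for $k$. The octahedral axiom therefore identifies the cone of $\tau_{\le n+k-1}\to\tau_{\le n+k}$ with the fibre of the projection between the right-hand sides. This gives
$$\operatorname{gr}^F\mathcal V_k[-n-k]\cong R\tilde\pi_*(\Omega_M^k\otimes\mathcal L)[-k],$$
which is the first assertion.

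In [MSY1], $\pi$ is a projective morphism of varieties with integral fibres and a section $s$. A relatively ample bundle $\Theta$ identifies the formal neighbourhoods of the zero sections in $\operatorname{Pic}^0(M/B)$ and $T^*B$. The conjecture asserts our isomorphism algebraically on this formal scheme, with $\mathcal L$ replaced by the dual Poincaré bundle normalized along $s$. (Their additional twist by $(\Omega_B^n)^{-1}$ converts right $\mathcal D$-modules to left ones.) Two comparisons remain.

*Algebraicity.* Replace the Dolbeault resolution by the Thom–Sullivan resolution for a finite affine cover of $M$. This is again a graded-commutative algebra. Replace $\omega$ by a cocycle representing $c_1(\Theta)\in H^1(M,\Omega^1_M)$, normalized to match $[\omega]$. The same formulas define $\mathcal L$ and (5) algebraically and compatibly on all infinitesimal neighbourhoods of the zero section. On a derived fibre, $u_k$ depends only on the class of $\omega$, and it agrees with the analytic map by GAGA. So the algebraic map is an isomorphism too.

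*The kernel.* The identification in [MSY1, Proposition 1.4] is the exponential of the linear map
$$\Omega^1_B\to R^1\pi_*\mathcal O_M,\qquad dt_j\mapsto[f_j],$$
up to a nonzero constant. Constants are harmless because $\operatorname{gr}^F\mathcal V_k$ is graded. The two kernels then differ by $s^*\mathcal L$, which is determined by the class $s^*f\in H^1(B,T_B)$ of $\sum s^*f_j\otimes\partial/\partial t_j$.

We can arrange that this class vanishes. The smooth locus of $\pi$ is a group scheme with identity $s$ [MSY1, Proposition 1.2], and its complement has codimension at least two. So $[-1]^*\Theta$ extends to a line bundle $\Theta'$ on $M$. It is numerically equivalent to $\Theta$ on a general fibre. The same holds on every fibre, since $\operatorname{Pic}^\tau$ is open and closed in $\operatorname{Pic}(M/B)$ [Kl].

Replace $\Theta$ by the relatively ample bundle $\Theta\otimes\Theta'$. This doubles the linear map above, as one checks on smooth fibres. The new bundle is symmetric, while $[-1]$ fixes $s$ and negates each $v_j$. Hence $s^*f=-s^*f=0$. ∎

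## 5. Proof of Theorem B

Let $N$ be a power series in $\hbar$ whose coefficients are contractions. Sorting by bidegree gives
$$e^{-N}d_\hbar e^N=\hbar\partial+\bar\partial_N+T_N,\qquad \bar\partial_N=\bar\partial+\hbar[\partial,N], \tag{6}$$
where $T_N=[\bar\partial,N]+\frac\hbar2[[\partial,N],N]$ has bidegree $(-1,2)$.

The equation $T_N=0$ is the Maurer–Cartan equation for the Beltrami differential $\hbar N$. Its solutions describe the formal deformations $\mathcal M$ of $M$. For such a solution, $(\mathcal A_M^{k,\bullet}[[\hbar]],\bar\partial_N)$ is the Dolbeault resolution of $\Omega^k_{\mathcal M}$, and $\partial$ induces the exterior derivative. Twistor type means that $N$ can be chosen admissible modulo $\hbar$.

**Proposition 5.1.** *There exist such an $N$ with $T_N=0$, a $d_\hbar$-closed form $\lambda\in A^2(B)[[\hbar]]$, and $a\in A^{0,1}(M)[[\hbar]]$, for which*
$$\Omega=\sigma+\omega+\pi^*\lambda+d_\hbar a$$
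*lies in $e^NF^2$.*

*Proof.* Define $\Omega$ by this formula for arbitrary $\lambda$ and $a$. Its $(2,0)$-part is $\sigma_\lambda=\sigma+\pi^*\lambda^{2,0}$. We have $\iota_j\sigma_\lambda=dt_j$ and $\sigma_\lambda^n=\sigma^n$, as one checks where $\pi$ is submersive. So there is a unique contraction $N$ with $N\sigma_\lambda=\Omega^{1,1}$. It satisfies
$$e^{-N}\Omega=\sigma_\lambda+R,\qquad R\in A^{0,2}(M)[[\hbar]],$$
and $N(dt_j)=\iota_j\Omega^{1,1}\equiv f_j\pmod\hbar$.

Let $\rho$ be $e^{-N}\pi^*$ followed by projection to $(0,\bullet)$-forms. Then $\rho\equiv\rho_0\pmod\hbar$. Apply (6) to $\sigma_\lambda+R$ and take the $(0,3)$-part. This gives
$$\bar\partial_NR=\rho(d_\hbar\lambda). \tag{7}$$

We make $R$ vanish order by order, starting from $\lambda=a=0$. Suppose $R=\hbar^mR_m+O(\hbar^{m+1})$ with $m\ge0$. Since $\rho_0$ is injective, (7) shows that $d_\hbar\lambda=O(\hbar^m)$ and that $\bar\partial R_m\in\operatorname{im}\rho_0$. The cokernel of $\rho_0$ is acyclic by Corollary 3.3. So there are $\lambda'$ and $a'$ with
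$$R_m+\rho_0(\lambda')+\bar\partial a'=0 .$$
Replace $(\lambda,a)$ by $(\lambda+\hbar^m\lambda',\,a+\hbar^ma')$. Let $\Omega'$ be the new form and $\sigma'$ its $(2,0)$-part. With the old $N$,
$$e^{-N}\Omega'\equiv\sigma'+\hbar^m\gamma\pmod{\hbar^{m+1}},$$
where $\gamma$ is the $(1,1)$-part of $e^{-N}\pi^*\lambda'$.

Locally $\gamma=\sum dt_j\wedge\eta_j$ with $(0,1)$-forms $\eta_j$. The contraction $N'$ determined by $N'\sigma'=\gamma$ is therefore $-\sum\eta_j\wedge\iota_j$. Since $\iota_jdt_l=0$, it satisfies $N'\gamma=0$. Thus
$$\sigma'+\hbar^m\gamma=e^{\hbar^mN'}\sigma'$$
exactly, even when $m=0$. Contractions commute, so the new error $R$ is $O(\hbar^{m+1})$.

In the limit $R=0$, and (7) gives $d_\hbar\lambda=0$. Then $\Omega=e^N\sigma_\lambda$ is $d_\hbar$-closed, so $T_N\sigma_\lambda=0$ by (6). The derivation $T_N$ is contraction with a $T_M$-valued $(0,2)$-form, and $\sigma_\lambda$ is nondegenerate. Hence $T_N=0$. In particular $N$ is admissible modulo $\hbar$. ∎

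Now let $\mathcal M$ be any deformation of twistor type, given by $N$. Put $\widehat{\mathcal R}=(\mathcal A[[\hbar]],d_\hbar)$. The ideals $\mathsf F^k=e^NF^k$ are subcomplexes, and $\mathsf F^i\mathsf F^j\subset\mathsf F^{i+j}$. By (6), $\widehat{\mathcal R}/\mathsf F^{k+1}$ represents $R\pi_*(\Omega^{\le k}_{\mathcal M},\hbar d)$.

Write $Z^\wedge=R\varprojlim_m Z\otimes^{\mathbf L}_{\mathbb C[\hbar]}\mathbb C[\hbar]/\hbar^m$ for derived completion. The map
$$P_k\mathcal R\longrightarrow\widehat{\mathcal R}/\mathsf F^{k+1}$$
is a map of torsion-free complexes, and its reduction modulo $\hbar$ is $u_k$. So it is a quasi-isomorphism modulo every $\hbar^m$. The target is derived complete, since its terms are power series with coefficients in fine sheaves. Therefore
$$(P_k\mathcal R)^\wedge\cong\widehat{\mathcal R}/\mathsf F^{k+1}. \tag{8}$$
Comparing $k$ with $k-1$ as in §4 gives
$$\operatorname{Sp}(\widetilde{\mathcal V}_k)^\wedge\cong R\pi_*\Omega^k_{\mathcal M}[n]. \tag{9}$$

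It remains to invert $\hbar$. All weights of $P_k\mathcal R$ are at least $-2n$. By Lemma 2.1(b), the cone of $P_kK\otimes\mathbb C[\hbar]\to P_k\mathcal R$ is represented by the quotient of $P_k\mathcal R$ by its nonnegative weights. This quotient is killed by $\hbar^{2n}$. So it is unchanged by completion, and it vanishes when $\hbar$ is inverted.

The completion of $P_kK\otimes\mathbb C[\hbar]$ is $P_kK\otimes\mathbb C[[\hbar]]$. Indeed, by constructibility each point has a basis of neighbourhoods whose cohomology equals the finite-dimensional stalk. Thus (8) yields
$$P_kK\otimes\Lambda\cong(\widehat{\mathcal R}/\mathsf F^{k+1})[\hbar^{-1}]. \tag{10}$$
This map is induced by the inclusion of constants, so it is the natural one. Comparing $k$ with $k-1$ completes the proof. ∎

## 6. A multiplicative model of the perverse filtration

For each local holomorphic vector field $u$ on $B$, adjoin to $\mathcal R$ an odd generator $\xi(u)$ and an even generator $y(u)$. They are additive in $u$ and satisfy
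$$\xi(gu)=g\,\xi(u),\qquad y(gu)=g\,y(u)+\hbar\,dg\wedge\xi(u)\qquad(g\in\mathcal O_B).$$
Call the resulting sheaf of graded-commutative algebras $\mathcal W$. In coordinates $\mathcal W=\mathcal R[\xi_j,y_j]$, where $\xi_j=\xi(\partial/\partial t_j)$ and $y_j=y(\partial/\partial t_j)$. In $\mathcal W$ we give $\xi_j$ bidegree $(0,1)$ and $y_j$ bidegree $(1,1)$. Both have weight $-1$.

Extend $\bar\partial$ by zero on the new generators. The derivations
$$d'=\hbar\partial+\sum y_j\,\partial/\partial\xi_j,\qquad I=\sum\xi_j\iota_j$$
are globally defined. Let $\ell_j=\iota_j\partial+\partial\iota_j$ be the Lie derivative along $v_j$, and put $\ell=\sum\xi_j\ell_j$. Define
$$d''=\bar\partial+[I,d']=\bar\partial-\sum y_j\iota_j+\hbar\ell .$$
The $v_j$ commute, so $[I,[I,d']]=0$. Hence $d'+d''=e^I(d'+\bar\partial)e^{-I}$ has square zero. Thus $\mathcal W$ is a double complex, with differentials of bidegrees $(1,0)$ and $(0,1)$ that preserve weights. Setting $\xi=y=0$ gives a map of differential graded algebras $\epsilon:\mathcal W\to\mathcal R$.

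Truncate in the second direction:
$$Q_k\mathcal W=\bigoplus_{q<k}\mathcal W^{\bullet,q}\ \oplus\ \ker\big(d''|_{\mathcal W^{\bullet,k}}\big).$$
These are subcomplexes, and the Leibniz rule gives
$$Q_i\mathcal W\cdot Q_j\mathcal W\subset Q_{i+j}\mathcal W. \tag{11}$$

**Lemma 6.1.** *Every $d''$-cocycle of $\overline{\mathcal W}$ lifts locally to a $d''$-cocycle of $\mathcal W$. Hence $Q_k$ commutes with reduction modulo $\hbar$.*

*Proof.* Work on stalks. The $\ell_j$ preserve $\sigma$, so they commute with $w$. By (1), conjugation by $w$ identifies $(\mathcal W,d'')$, up to regrading, with
$$\big(\overline{\mathcal C}[\xi][\hbar],\ d_{\overline{\mathcal C}}+\hbar\ell\big).$$
This differential anticommutes with each $\xi_j$. So it suffices to lift a cocycle $x_0\in\overline{\mathcal C}$.

Consider the auxiliary complex $(\mathcal C[\xi],\,d_{\mathcal C}+\ell)$, filtered by degree in $\xi$. Here $[I,d_{\mathcal C}]=\hbar\ell$ and $[I,\ell]=0$. After inverting $\hbar$, we get
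$$d_{\mathcal C}+\ell=e^{I/\hbar}\,d_{\mathcal C}\,e^{-I/\hbar}.$$
So the spectral sequence of the filtration degenerates at $E_1$ after inverting $\hbar$. Its first page $\mathcal H^\bullet(\mathcal C)[\xi]$ is torsion-free. By induction on the page, all its differentials vanish.

Lift $x_0$ to a cocycle of $\mathcal C$, using Lemma 2.1(a). By degeneration, this lift extends to a cocycle for $d_{\mathcal C}+\ell$. Its reduction modulo $\hbar$ is a sum $x_0+\dots+x_n$, where $x_m$ has degree $m$ in $\xi$ and
$$d_{\overline{\mathcal C}}\,x_{m+1}+\ell x_m=0.$$
Then $\sum\hbar^mx_m$ is the required lift. ∎

**Proposition 6.2.** *The map $\epsilon:(Q_k\mathcal W)_0\to\mathcal R_0$ represents $P_kK\otimes\mathbb C\to K\otimes\mathbb C$.*

*Proof.* Modulo $\hbar$, the total differential of $\mathcal W$ is the $\mathcal O_B$-linear operator
$$\bar\partial-\sum y_j\iota_j+\sum y_j\,\partial/\partial\xi_j .$$
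Conjugation by $w$ turns it into the differential in (4), compatibly with the augmentations.

Take a $(p,q)$-form multiplied by a monomial of degree $m$ in $\xi$ and $y$. In $\overline{\mathcal W}$ it has weight $-\kappa$, where $\kappa=p+m$, and second degree $q+m$. After applying $w$, its degree in $\overline{\mathcal C}$ is
$$2n-p+q=2n-\kappa+(q+m).$$
By Lemma 6.1, $w$ therefore identifies the weight $-\kappa$ part of $\overline{Q_k\mathcal W}$ with the weight $\kappa-2n$ part of $P_{k+n-\kappa}\mathcal A$, up to an even shift.

It follows that $\overline{Q_k\mathcal W}$ has bounded coherent cohomology. The cohomology of its derived fibre at $b$ injects into $H$, and by (3) the image is
$$\bigoplus_\kappa w^{-1}\big(P_{k+n-\kappa}H^{2n-\kappa}\big)=P_kH .$$

Choose a retraction $\mathcal C\to\tau_{\le n+k}\mathcal C$ using Lemma 2.1(a). It induces a retraction $\mathcal R\to P_k\mathcal R$ in the graded derived category, whose reduction is $\mathcal O_B$-linear. By the previous paragraph, the composite
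$$Q_k\mathcal W\to\mathcal R\to P_k\mathcal R$$
is an isomorphism modulo $\hbar$. So $\hbar$ acts bijectively on each cohomology sheaf of its cone. In each cohomological degree the weights are bounded below, so the cone is zero.

In particular $(Q_k\mathcal W)_0$ lies in ${}^pD^{\le n+k}$. Hence $\epsilon$ factors through $P_kK\otimes\mathbb C$, and the factorization is the isomorphism just constructed. ∎

## 7. Proof of Theorem A

Take $N$ and $\Omega$ from Proposition 5.1. Put $\mathcal S=\widehat{\mathcal R}[\hbar^{-1}]$, with the induced filtration $\mathsf F$. By (10) for $k=2n$, the algebra map $\mathcal R_0\otimes\Lambda\to\mathcal S$ is a quasi-isomorphism. So $\mathcal S$ represents $K\otimes\Lambda$ with its cup product. Put $\mathsf Q_k=(Q_k\mathcal W)_0\otimes\Lambda$. By (10) and Proposition 6.2,
$$\epsilon:\mathsf Q_k\longrightarrow\mathcal S/\mathsf F^{k+1}\quad\text{is a quasi-isomorphism.} \tag{12}$$

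**Step 1: a graded model.** Let $\mathcal S[z,dz]$ be the algebra of polynomial forms on the line with coefficients in $\mathcal S$. Define
$$Z_k=\{(x,\gamma)\in\mathsf Q_k\times\mathcal S[z,dz]:\gamma(0)=\epsilon x\},\qquad \mathcal G_k=\{(x,\gamma)\in Z_k:\gamma(1)\in\mathsf F^k\}.$$
The projection $Z_k\to\mathsf Q_k$ is a homotopy equivalence. Evaluation at $1$ is a surjection $Z_k\to\mathcal S$, homotopic to $(x,\gamma)\mapsto\epsilon x$. By (12), the surjection $Z_k\to\mathcal S/\mathsf F^{k+1}$ has acyclic kernel. The surjection
$$\mathcal G_k\longrightarrow\mathsf F^k/\mathsf F^{k+1}\simeq V_k[-n-k]\otimes\Lambda$$
has the same kernel, so it is a quasi-isomorphism.

Both $\mathsf Q$ and $\mathsf F$ are multiplicative. Hence $\mathcal G=\bigoplus_{k\ge0}\mathcal G_k$ is a sheaf of commutative differential graded algebras with $\mathcal G_i\mathcal G_j\subset\mathcal G_{i+j}$. Evaluation at $1$ is an algebra map $\mathcal G\to\mathcal S$. It is a quasi-isomorphism, because it is one on each graded piece of $\mathsf F$. This proves the existence of a multiplicative decomposition over $\Lambda$, already on the level of algebras.

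Let $h$ be the endomorphism of $K\otimes\Lambda$ that acts by $k$ on $\mathcal G_k$. Writing $\mu$ for cup product, we have
$$h\mu=\mu(h\otimes1+1\otimes h),\qquad (h-k)|_{P_k}\ \text{factors through }P_{k-1}. \tag{13}$$

**Step 2: the class of $\omega$.** The complex $\mathsf F^3$ lives in degrees at least three, so $H^2(B,\mathsf F^2)=H^2(B,\mathcal G_2)$. Since $\Omega\in\mathsf F^2$, we get $h[\Omega]=2[\Omega]$. Under the identification of $\mathcal R_0$ with the de Rham algebra,
$$[\hbar\Omega]\equiv[\omega]+\hbar^{-1}[\sigma]\pmod{\pi^*H^2(B,\Lambda)}.$$
The subspace $\pi^*H^2(B,\Lambda)$ is $P_0H^2$, and $h$ kills it. By Lemma 2.1(c) and (13), $h[\sigma]\equiv[\sigma]$ modulo this subspace. Therefore
$$h[\omega]\equiv2[\omega]+\hbar^{-1}[\sigma]\pmod{\pi^*H^2(B,\Lambda)}. \tag{14}$$

**Step 3: descent.** Let $\Bbbk$ be $\mathbb Q$ or $\mathbb R$. Choose a $\Bbbk$-linear map $c:\Lambda\to\Bbbk$ with $c(1)=1$ and $c(\hbar^{-1}\mathbb C)=0$. Define
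$$h_\Bbbk:\ K\otimes\Bbbk\longrightarrow K\otimes\Lambda\xrightarrow{\ h\ }K\otimes\Lambda\xrightarrow{\,1\otimes c\,}K\otimes\Bbbk .$$
The last arrow is a map of $(K\otimes\Bbbk)$-bimodules and respects $P$. So $h_\Bbbk$ also satisfies (13).

The second property in (13) gives $\prod_{k=0}^{2n}(h_\Bbbk-k)=0$. The spectral projectors of $h_\Bbbk$ thus split $K\otimes\Bbbk$ into summands $K_{(k)}\cong V_k[-n-k]\otimes\Bbbk$. By the first property, the component $K_{(i)}\otimes K_{(j)}\to K_{(l)}$ of cup product is killed by $l-i-j$. So the decomposition is multiplicative. Taking $\Bbbk=\mathbb Q$ proves the first assertion.

**Step 4: Deligne's decomposition.** Suppose that $[\omega]$ is defined over $\Bbbk$. By (14), we have $h_\Bbbk[\omega]=2[\omega]+2\pi^*\beta$ for some $\beta\in H^2(B,\Bbbk)$. Then $\vartheta=[\omega]+\pi^*\beta$ lies in the second summand. Since $K_{(2n+2)}=0$, we get $\vartheta^{n+1}=0$.

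For any decomposition, let $\omega_j$ be the component of cup product with $[\omega]$ that raises the index by $j$. Deligne's decomposition is the unique one satisfying $(\operatorname{ad}\omega_2)^{1-j}\omega_j=0$ for all $j\le1$ [De, §3]. For our decomposition, $\omega_2=\vartheta$ and $\omega_0=-\pi^*\beta$ commute, and all other components vanish. So it is Deligne's. ∎

## 8. Proof of Corollary D

Let $X\to\mathbb A^1$ be the moduli space of stable $\hbar$-connections. We use the following standard facts [Si, HT]. The map is smooth and $\mathbb G_m$-equivariant, with fibres $M_{\rm Dol}$ at $0$ and $M_{\rm dR}$ at $1$. The fixed locus is projective, and every orbit has a limit at $0$. Analytically, $X$ is the twistor family of $M_{\rm Dol}$ over $\mathbb C$. After rescaling $\hbar$, Theorem B therefore applies to its completion along $M_{\rm Dol}$.

Put $J^q=H^q(X,\Omega^p_{X/\mathbb A^1})$. This is a graded $\mathbb C[\hbar]$-module of rank $\dim H^q(M_{\rm dR},\Omega^p)$. Its weights are bounded below and its weight spaces are finite-dimensional. This follows from local cohomology along the Białynicki-Birula strata, as in [Te, §2]: the functions along the attracting directions and the normal vectors to the strata both have positive weights. Hence $J^q$ is a direct sum of cyclic modules [We].

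Let $X_m\subset X$ be defined by $\hbar^m=0$, and put
$$E_m^q=\hbar^{m-1}H^q\big(X_m,\Omega^p_{X/\mathbb A^1}|_{X_m}\big).$$
By universal coefficients, $\dim E_m^q$ is the rank of $J^q$, plus the number of torsion summands of length at least $m$ in $J^q$ and $J^{q+1}$.

The analytic analogue of $E_m^q$ is computed by (9). The complex $\operatorname{Sp}(\widetilde{\mathcal V}_p)$ has weights at least $-2n$ and is constant from weight zero on. So for $m>2n$, the analytic space has dimension
$$g=\dim H^{q-n}(B,V_p)=\dim\operatorname{gr}^P_pH^{p+q}(M_{\rm Dol}).$$

We now compare the two spaces, using an invariant affine cover. The analytic space is the quotient of a Fréchet space of Čech cocycles by a continuous image of a Fréchet space. This image has finite codimension, so it is closed. The quotient is therefore a continuous representation of the circle, and it is spanned by the classes of weight vectors.

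Each weight space of analytic cohomology is algebraic. Indeed, filtering by powers of $\hbar$ and applying relative GAGA reduces this to equivariant coherent sheaves on the Hitchin base. There it holds because homogeneous entire functions are polynomials.

Thus $\dim E_m^q=g$ for every $m>2n$. In particular only finitely many torsion summands have length greater than $2n$. Taking $m$ large gives $\operatorname{rank}J^q=g$. ∎
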